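\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\tw}{tw}
\newcommand{\poi}{\mathbb{N}}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent\parbox{\textwidth}{(\thetbox) \emph{#1}}\par\medskip}

\title{Layered wheels and a grid theorem for induced subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We prove that every graph of sufficiently large treewidth has an induced subgraph of large treewidth that is a basic obstruction, a constellation, or a \textit{layered wheel}. A layered wheel of order $k$ is a union of $k$ disjoint paths, assembled recursively from a row of layered wheels of order $k-1$ by adding connecting paths and boundedly many hubs for each member of the row. The first two outcomes were already understood. The third covers graphs with no large wall or complete bipartite graph as an induced minor, where layered wheels were the known source of examples.
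\end{abstract}

\section{Introduction}\label{sec:intro}

We write $\poi$ for the positive integers and $\poi_k$ for $\{1,\ldots,k\}$. All graphs are finite and simple, and a set of vertices is identified with the subgraph it induces. Two sets of vertices are \textit{anticomplete} if they are disjoint and no edge runs between them. Paths need not be induced unless we say so. We follow \cite{diestel} for other terminology.

By the Grid Theorem of Robertson and Seymour \cite{GMV}, large treewidth forces a subdivision of the $r$-by-$r$ wall $W_{r\times r}$ as a subgraph. The series of papers to which \cite{tw7,tw16,tw17} belong is aimed at the corresponding problem for induced subgraphs.

\begin{question}[see \cite{tw16}]\label{q:main}
Which induced subgraphs are forced by large treewidth?
\end{question}

Three kinds of answer have been found. The \textit{$t$-basic obstructions} are $K_{t+1}$, $K_{t,t}$, the subdivisions of $W_{t\times t}$, and the line graphs of these subdivisions. A \textit{$(t,t)$-constellation} consists of a stable set of $t$ vertices and $t$ further pairwise anticomplete induced paths, such that each of the $t$ vertices has a neighbor in each path. Chudnovsky, Hajebi and Spirkl \cite{tw16} proved that these two kinds account for all graphs with a large complete bipartite induced minor, and they determined the unavoidable constellations. Basic obstructions also account for all graphs with a large wall as an induced minor \cite{aboulker}.

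The third kind are the layered wheels of Sintiari and Trotignon \cite{ST} and their later variants \cite{essential,CT}. They show that treewidth can be large when cliques are small and both induced minors are absent. General results for this remaining case include the existence of highly connected sets of vertices \cite{tw7} and upper bounds in terms of the number of vertices \cite{IX}. The closest to a description is \cite[Theorem~3.2]{tw17}, which yields many disjoint induced paths with an edge between every two of them. It does not control the other edges between those paths.

We prove that this case always contains a layered wheel, in the following sense. A \textit{strip of order $k$} is a graph together with $k$ disjoint oriented paths, its \textit{layers}, that cover all vertices. Each layer has a \textit{left end} and a different \textit{right end}. A \textit{crossing path} goes from a left end to a right end and contains no other end. A strip is \textit{flat} if all its edges belong to layers, and \textit{$w$-tight} if it has no $w$ pairwise anticomplete crossing paths. To \textit{trim} a strip is to delete an initial segment of one layer and a final segment of one layer. The two layers may coincide, and a segment may be empty or a whole layer.

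A \textit{$w$-layered wheel of order $k$} is a $w$-tight strip $W$ of order $k$ with the following property. If $k<w$, then $W$ has pathwidth less than $2w$. If $k\geq w$, then there are induced subgraphs $W_1,\ldots,W_n$ of $W$, called \textit{blocks}, and sets $H_1,\ldots,H_n$ of at most $w$ vertices each, called \textit{hubs}, such that:
\begin{enumerate}[{\rm (W1)}]
\item\label{W1} Each block is obtained by trimming either a flat strip of order $k-1$ or a $w$-layered wheel of order $k-1$. Among every $w$ consecutive blocks, one is of the second kind.
\item\label{W2} Each layer of $W$ meets each block in one of its trimmed layers or not at all, and visits the blocks in increasing order. The blocks $W_j$ and $W_{j+1}$ are glued along at least $k-2$ vertices, which are right ends of $W_j$ and left ends of $W_{j+1}$. The blocks are otherwise disjoint.
\item\label{W3} Every edge of $W$ belongs to a layer, belongs to a block, or is incident with a hub.
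\item\label{W4} A hub in $H_j$ has no neighbor in $W_i$ unless $|i-j|\leq 5$.
\end{enumerate}

Thus $W$ is a row of smaller wheels, each with a layer passing over it. The only further edges come from hubs, and only boundedly many hubs appear before the next smaller wheel.

Here is the simplest example. Let $R_1$ be an edge. To form $R_k$, glue the right ends of one copy of $R_{k-1}$ to the left ends of another by any bijection. Then add a new layer on three vertices, and join its middle vertex to all glued vertices. No two crossing paths are anticomplete: if one uses the middle vertex then the other contains a neighbor of it, and otherwise both cross the first copy. So $R_k$ is a $2$-layered wheel with two blocks and one hub.

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $t\in\poi$ there exists $w\in\poi$ such that for every $k\in\poi$, there is a constant $f_{\ref{thm:main}}=f_{\ref{thm:main}}(k,t)$ with the following property. Every graph $G$ with $\tw(G)>f_{\ref{thm:main}}$ has an induced subgraph that is one of the following.
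\begin{enumerate}[{\rm (a)}]
\item\label{main_a} A $t$-basic obstruction.
\item\label{main_b} A $(t,t)$-constellation.
\item\label{main_c} A $w$-layered wheel of order at least $k$.
\end{enumerate}
\end{theorem}

The first two outcomes have large treewidth when $t$ is large. Contracting the layers of a $w$-tight strip of order $k$ gives a $k$-vertex graph with no stable set of size $w$, so such a strip has treewidth at least $k/w-1$. Since $w$ does not depend on $k$, we obtain a characterization.

\begin{corollary}
A hereditary class has bounded treewidth if and only if, for some $t$, it contains no $t$-basic obstruction and no $(t,t)$-constellation, and for every $w$, the $w$-layered wheels in it have bounded order.
\end{corollary}

Alecu, Bonnet, Bureo Villafana and Trotignon \cite{essential} showed that every graph is an unavoidable induced subgraph in some class of unbounded treewidth. So no answer to Question~\ref{q:main} can exclude a fixed graph from all its outcomes, and in ours the parameter $w$ depends on the class. They also introduced an abstract notion of layered wheel, which inspired our definition but differs from it. In particular, we let the layer that passes over a block change from one block to the next, so our layers have no global order. We do not prescribe the neighbors of a hub within nearby blocks, and we do not claim that every $w$-layered wheel avoids outcomes \ref{main_a} and \ref{main_b}.

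\section{Strips and an outline of the proof}\label{sec:outline}

A graph is \textit{$t$-tame} if it has no $K_{t,t}$ subgraph and has neither $K_{t,t}$ nor $W_{t\times t}$ as an induced minor. A \textit{substrip} of a strip $G$ is a strip that is an induced subgraph of $G$ and whose layers are crossing paths of $G$. Every crossing path of a substrip is a crossing path of $G$, so substrips inherit tightness. Most of our work goes into the following Menger-type theorem.

\begin{theorem}\label{thm:strip}
For every $t\geq2$ there exists $w\in\poi$ such that for every $k\in\poi$, every $t$-tame strip of sufficiently large order has a substrip of order $k$ that is flat or a $w$-layered wheel.
\end{theorem}

Until the end of Section~\ref{sec:wheel} we fix $t\geq 2$, write ``tame'' for ``$t$-tame,'' and let all constants depend on $t$. K\"uhn and Osthus \cite{KO} proved that for every graph $F$, graphs with no $K_{t,t}$ subgraph and no induced subdivision of $F$ have bounded average degree. Hence we may fix $d\in\poi$ such that every tame graph is $d$-degenerate. We need two more tools.

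\begin{theorem}[Gartland, Korhonen, Lokshtanov \cite{GKL}; Hendrey, Norin, Steiner, Turcotte \cite{HNST}]\label{thm:bdd}
For all $n,\Delta\in\poi$ there exists $m\in\poi$ such that if a graph of maximum degree at most $\Delta$ has $m$ disjoint paths from a set $A$ to a set $B$, then it has $n$ pairwise anticomplete such paths.
\end{theorem}

\begin{lemma}\label{lem:ramsey}
For all $c,\ell,p\in\poi$ there exists $f$ such that for all $\ell',q\in\poi$ there exists $g$ with the following property. Let $|U|\geq f$ and $|U'|\geq g$, and color with $c$ colors the pairs consisting of an $\ell$-subset of $U$ and an $\ell'$-subset of $U'$. Then there are a $p$-subset of $U$ and a $q$-subset of $U'$ on which the coloring is constant.
\end{lemma}
\begin{proof}
We may assume that $|U|=f$. Apply Ramsey's theorem to $U'$, labeling each $\ell'$-subset by the coloring it induces on the $\ell$-subsets of $U$. Then apply Ramsey's theorem to $U$.
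\end{proof}

It matters below that $f$ depends on neither $\ell'$ nor $q$.

The proof of Theorem~\ref{thm:strip} is by induction on $k$. In Section~\ref{sec:tight} we reduce to a tight strip that can be swept from left to right. In Section~\ref{sec:frames} we find a row of \textit{cells}. Each cell links large sets on its left to large sets on its right, and each can be bypassed by a path that hardly touches it. The bypasses exist because a cell is closed off at the first moment it becomes well linked. In Section~\ref{sec:wheel} we find a block in each cell by induction, and use Ramsey's theorem to make consecutive blocks fit. Linkedness ensures that nothing is lost along the row, however long it is. The bypasses supply the additional layer. Section~\ref{sec:tw} derives Theorem~\ref{thm:main}.

\section{Flat strips and tight strips}\label{sec:tight}

The contraction argument in our first lemma is adapted from \cite{GKL,HNST,korhonen}.

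\begin{lemma}\label{lem:dichotomy}
For every $n\in\poi$, every tame strip of sufficiently large order has a substrip of order $n$ that is flat or $t$-tight.
\end{lemma}
\begin{proof}
We first show the following.

\sta{\label{st:hub}For every $p\in\poi$, every tame strip $G$ of sufficiently large order has either a flat substrip of order $n$, or a vertex $v$ and a substrip of order $p$ avoiding $v$ in which every crossing path contains a neighbor of $v$.}

Since $G$ is $d$-degenerate, $E(G)$ can be partitioned into star forests $F_1,\ldots,F_{2d}$. Let $m_{2d}$ be given by Theorem~\ref{thm:bdd} for $n$ and $\Delta=4d$, and let $m_{i-1}=(p+1)m_i$. Suppose that the second outcome fails, and let $G_0$ be a substrip of order $m_0$. For $i=1,\ldots,2d$ we find a substrip $G_i$ of $G_{i-1}$ of order $m_i$ within which $F_i$ has maximum degree at most two. Theorem~\ref{thm:bdd} applied to $G_{2d}$ then gives the first outcome.

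The components of $F_i$ within $G_{i-1}$ partition $V(G_{i-1})$ into stars, some possibly trivial. Suppose that there are $m_i$ crossing paths no two of which meet the same star. We may choose them induced, and then they form the required $G_i$.

Otherwise, apply Menger's theorem after contracting the stars. We obtain $r<m_i$ stars, with centers $v_1,\ldots,v_r$, that meet every crossing path of $G_{i-1}$. Let $\lambda_j$ be the largest number of disjoint crossing paths of $G_{i-1}$ avoiding $N[v_1]\cup\cdots\cup N[v_j]$. Then $\lambda_0=m_{i-1}$ and $\lambda_r=0$, so $\lambda_{j-1}-\lambda_j\geq p+1$ for some $j$. By Menger's theorem, some set $Y$ of $\lambda_j$ vertices meets all crossing paths counted in the definition of $\lambda_j$. Take $\lambda_{j-1}$ paths as in the definition of $\lambda_{j-1}$. At least $p$ of them avoid $Y\cup\{v_j\}$, and every crossing path in their union meets $N(v_j)$. This is the second outcome, a contradiction. This proves \eqref{st:hub}.
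\medskip

Apply \eqref{st:hub} $t(d+1)$ times, each time to the substrip just found. Unless we find a flat substrip, we obtain a substrip of order $n$ and $t(d+1)$ vertices outside it, each with a neighbor in each of its crossing paths. Some $t$ of these vertices form a stable set. Together with $t$ pairwise anticomplete crossing paths they would give a $K_{t,t}$ induced minor. So the substrip is $t$-tight.
\end{proof}

The next lemma will limit the number of consecutive flat blocks.

\begin{lemma}\label{lem:grid}
There are $q,r\in\poi$ such that no tame graph contains pairwise anticomplete induced paths $P_1,\ldots,P_r$, with union $P$, and pairwise anticomplete connected sets $C_1,\ldots,C_q$ satisfying the following.
\begin{itemize}
\item Each $P_i$ meets each $C_j$ in a non-empty subpath, and meets $C_1,\ldots,C_q$ in this order.
\item No vertex of $C_j\setminus P$ has a neighbor in $P\setminus C_j$.
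\end{itemize}
\end{lemma}
\begin{proof}
Choose $n$ large in terms of $t$, then $r$ large in terms of $n$, and then $q$ large in terms of $r$. Let $\Gamma_j$ be the graph on $\poi_r$ in which $i$ and $i'$ are adjacent if some component of $C_j\setminus P$ has neighbors in both $P_i$ and $P_{i'}$. Each $\Gamma_j$ is connected. By the pigeonhole principle and renumbering, we may assume that $\Gamma_1=\cdots=\Gamma_n=\Gamma$.

Suppose that some $i$ has $t$ neighbors in $\Gamma$. For $j\in\poi_t$, take the union of $P_i\cap C_j$ with the components of $C_j\setminus P$ adjacent to it. These $t$ sets and the paths indexed by those $t$ neighbors give a $K_{t,t}$ induced minor.

So $\Gamma$ has maximum degree less than $t$, and hence it has an induced path on $n$ vertices, say $1,\ldots,n$ in order. For $i<n$ and $j\leq n$ of the same parity, choose a component $D_{i,j}$ of $C_j\setminus P$ adjacent to $P_i$ and $P_{i+1}$. It is adjacent to no other path among $P_1,\ldots,P_n$, and the sets $D_{i,j}$ are pairwise anticomplete. Keep only these sets and $P_1,\ldots,P_n$, and contract each $D_{i,j}$ and each $P_i\cap C_j$. The result contains a large subdivided wall as an induced subgraph, a contradiction.
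\end{proof}

A strip of order $m$ is \textit{taut} if no proper induced subgraph contains $m$ disjoint crossing paths. Every strip of order at least $m$ has a taut substrip of order $m$. A \textit{cut} of a strip is a set with exactly one vertex on each layer, such that no edge joins a vertex before it to a vertex after it. The following is a standard uncrossing argument.

\begin{lemma}\label{lem:cuts}
Let $G$ be a taut strip of order $m$, with set of left ends $A$ and set of right ends $B$. Then there are cuts $A=Y_0,Y_1,\ldots,Y_p=B$ such that each $Y_i$ arises from $Y_{i-1}$ by replacing some vertices with their successors on their layers. In particular, $G$ has pathwidth less than $2m$.
\end{lemma}
\begin{proof}
By Menger's theorem and tautness, each vertex $v$ lies in a set of $m$ vertices meeting all crossing paths. Such a set is a cut $Y_v$. Cuts are closed under the layerwise minimum $\wedge$ and the layerwise maximum $\vee$. Take a maximal chain of cuts. If a vertex $v$ lay strictly between $Y_{i-1}$ and $Y_i$, we could insert $(Y_v\vee Y_{i-1})\wedge Y_i$. So the chain is as required, and the sets $Y_{i-1}\cup Y_i$ form a path decomposition.
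\end{proof}

\section{Frames}\label{sec:frames}

Let $U,U',I$ be disjoint sets of vertices. A path runs \textit{through} $I$ if its interior is contained in $I$. The pair $(U,U')$ is \textit{$(\ell,\ell',n)$-linked through $I$} if every $\ell$-subset of $U$ is joined to every $\ell'$-subset of $U'$ by $n$ disjoint paths through $I$. This property passes to subsets of $U$ and $U'$. Our first step is to make $I$ connected.

\begin{lemma}\label{lem:component}
For all $\ell,p\in\poi$ there exists $f$ such that for all $\ell',q,N\in\poi$ there exists $g$ with the following property. Let $H$ have no $K_{4d+2}$ subgraph and no $K_{t,t}$ induced minor. Let $(U,U')$ be $(\ell,\ell',tN)$-linked through $I$ in $H$, where $|U|\geq f$ and $|U'|\geq g$. Then there are a component $K$ of $I$, a $p$-subset $V$ of $U$ and a $q$-subset $V'$ of $U'$ such that:
\begin{itemize}
\item every vertex of $V\cup V'$ has a neighbor in $K$; and
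\item $(V,V')$ is $(\ell,\ell',N)$-linked through $K$, by paths with non-empty interior.
\end{itemize}
\end{lemma}
\begin{proof}
Assume that $|U|=f$. We shrink $U$ and $U'$ a bounded number of times, and the loss in $U$ never depends on $\ell'$, $q$ or $N$. By Ramsey's theorem, we may assume that $U$ and $U'$ are stable.

\sta{\label{st:onecomp}If $(U,U')$ is $(\ell,\ell',1)$-linked through $I$, then after shrinking $U$ and $U'$, some component of $I$ contains a neighbor of every vertex of $U\cup U'$.}

For $y\in U'$, let $\mathcal U(y)$ consist of the sets $N(K)\cap U$ for the components $K$ of $I$ adjacent to $y$, and the sets $\{u\}$ for the neighbors $u\in U$ of $y$. Shrink $U'$ so that all these families equal one family $\mathcal U$. By linkedness, $\bigcup\mathcal U$ misses fewer than $\ell$ vertices of $U$. Let $U_1,\ldots,U_s$ be a minimal subfamily with the same union, and choose $u_i\in U_i$ lying in no other member of the subfamily.

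Suppose that $s\geq t$, and fix $t$ vertices of $U'$. For $i\in\poi_t$, start with $u_i$. For each of the fixed vertices $y$ that is not adjacent to $u_i$, add a component $K$ adjacent to $y$ with $N(K)\cap U=U_i$. This gives $t$ pairwise anticomplete connected sets, each adjacent to all $t$ fixed vertices, a contradiction.

So some $U_i$ has size at least $(|U|-\ell)/t$, which we may assume is at least $t$. Every $y\in U'$ is adjacent to a component $K$ with $N(K)\cap U=U_i$. There are fewer than $t$ such components, as $H$ has no $K_{t,t}$ induced minor. So one of them is adjacent to at least $|U'|/t$ vertices of $U'$. This proves \eqref{st:onecomp}.
\medskip

Take a component $K$ as in \eqref{st:onecomp}. Color a pair of subsets according to whether they are joined by $N$ disjoint paths through $K$ with non-empty interior, and apply Lemma~\ref{lem:ramsey}. If the answer is always yes, we are done. Otherwise the new pair $(U,U')$ is $(\ell,\ell',(t-1)N)$-linked through $I\setminus K$, and we repeat. If we never succeed, we find $t$ components each adjacent to every vertex of the final set $U$. This gives a $K_{t,t}$ induced minor, a contradiction.
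\end{proof}

Let $G$ be a strip with sets of ends $A$ and $B$. Let $N\in\poi$, and let $\rho:\poi\to\poi$ satisfy $\rho(\ell)\geq\ell$ for all $\ell$. An \textit{$(N,\rho)$-frame} in $G$ is a sequence of disjoint sets
$$T_0,K_1,T_1,\ldots,K_{n-1},T_{n-1},K_n,$$
with integers $\ell_j\geq N$ such that $|T_j|\geq\rho(\ell_j)$ for $0\leq j<n$, that satisfies \ref{F1}--\ref{F5} below. We put $T_n=\varnothing$ and call $Z_j=T_{j-1}\cup K_j\cup T_j$ the $j$th \textit{cell}.
\begin{enumerate}[{\rm (F1)}]
\item\label{F1} We have $T_0\subseteq A$. No other set of the frame meets $A$, and only $K_n$ meets $B$.
\item\label{F2} Every edge with both ends in $Z_1\cup\cdots\cup Z_n$ has both ends in one cell.
\item\label{F3} Every vertex of $T_{j-1}\cup T_j$ has a neighbor in $K_j$. For $j<n$, the set $K_j$ is connected and $(T_{j-1},T_j)$ is $(\ell_{j-1},\ell_j,N)$-linked through $K_j$. Every component of $K_n$ meets $B$, and every $\ell_{n-1}$-subset of $T_{n-1}$ is joined to $B\cap K_n$ by $N$ disjoint paths through $K_n\setminus B$.
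\item\label{F4} For each $j\in\poi_n$ there is a path from $A$ to $B$ that avoids $K_j$ and has at most six vertices with a neighbor in $K_j$. We call it a \textit{bypass} of $K_j$.
\item\label{F5} For each $v\in V(G)$, the cells meeting $N[v]$ lie among six consecutive cells.
\end{enumerate}

\begin{theorem}\label{thm:frame}
For all $N$ and $\rho$ as above, there exists $m\in\poi$ such that every tame taut strip of order $m$ has an $(N,\rho)$-frame.
\end{theorem}
\begin{proof}
Choose a multiple $M$ of four that is large in terms of $N$ and $\rho(tN)$, and let $L=M+1$. Choose $\theta$ large in terms of $L$ and $\rho(L)$, and $m$ large in terms of $\theta$. In each case, large means sufficient for the applications of Lemmas~\ref{lem:ramsey} and \ref{lem:component} below.

Let $Y_0,\ldots,Y_p$ be given by Lemma~\ref{lem:cuts}. We build the frame from left to right. At each step we have a cut $Y=Y_i$, called a \textit{boundary}, and the frame built so far ends with a $\theta$-subset $T$ of $Y$. The next step may shrink $T$, and $T$ is assigned the integer $L$. Initially $Y=A$ and $T$ is any $\theta$-subset of $A$.

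We define a list of \textit{stages}. If $Y$ meets $B$, the list is empty. Otherwise let $j_0$ be the least index greater than $i$ with $Y_{j_0}\cap Y=\varnothing$. The first stage is $(j_0,\varnothing)$. For $j=j_0+1,\ldots,p$ in turn we then list stages $(j,D)$, where $D$ starts as $Y_{j-1}\setminus Y_j$ and loses one vertex at a time until it is empty.

The graph $H$ of the stage $(j,D)$ is obtained from $G[Y_i\cup\cdots\cup Y_j]$ by contracting the edge from each vertex of $D$ to its successor. Its \textit{entries} are the vertices of $Y$. Its \textit{exits} are the images of the vertices of $Y_j$. The remaining vertices form the set $I$. Every layer has an entry, an exit, and an \textit{inner part} in $I$, which is connected or empty. The graph $H$ has no $K_{t,t}$ induced minor. It also has no $K_{4d+2}$ subgraph, since it arises from a $d$-degenerate graph by contracting a matching. The stage is \textit{linked} if the pair (entries, exits) is $(L,L,M)$-linked through $I$.

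\sta{\label{st:barely}Consider a stage that is either not linked or the first linked stage. Then there are $X\subseteq I$ with $|X|\leq M$ and two layers, possibly equal, whose inner parts avoid $X$, such that no component of $I\setminus X$ meets both inner parts.}

At the stage $(j_0,\varnothing)$ some layer has empty inner part, by the choice of $j_0$. We use this layer twice, with $X=\varnothing$.

If a stage is not linked, Menger's theorem gives $L$-sets $S$ of entries and $S'$ of exits, and a set $X$ of fewer than $M$ vertices, such that $X$ meets every path from $S$ to $S'$ through $I$.

Now consider the first linked stage, and assume that it is not $(j_0,\varnothing)$. The stages $(j-1,\varnothing)$ and $(j,Y_{j-1}\setminus Y_j)$ have the same paths from entries to exits through $I$, because $Y_{j-1}$ is a cut. So our stage arises from an unlinked one by removing a vertex $x$ from $D$. Every new path uses $x$. Hence we again have $S,S',X$ as above, now with $x\in X$ and $|X|\leq M$.

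In both cases $L>|X|$. So some layer with entry in $S$ avoids $X$ in $H$, and so does some layer with exit in $S'$. These two layers and $X\cap I$ are as required. This proves \eqref{st:barely}.
\medskip

Suppose first that some stage is linked. Consider the first one, say $(j,D)$, and take $X$ from \eqref{st:barely}. We add one or two cells, and $Y_j$ becomes the next boundary. Color a pair consisting of an $L$-subset of $T$ and an $L$-set of exits according to whether they are joined by $M/4$ disjoint paths through $I\setminus X$. Lemma~\ref{lem:ramsey} gives a large $U\subseteq T$ and a much larger set $U'$ of exits on which the answer is constant.

\smallskip
\textit{Case 1: the answer is yes.} Apply Lemma~\ref{lem:component} to obtain a component $K$ of $I\setminus X$ and sets $V\subseteq U$ and $V'\subseteq U'$, with $|V|=\rho(L)$ and $|V'|=\theta+1$. By \eqref{st:barely}, some layer $P$ has inner part disjoint from $X\cup K$, and hence anticomplete to $K$.

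If a vertex of $P$ before its exit is adjacent in $H$ to a member of $V'$, let $u$ be the first such vertex. Reroute $P$ from $u$ to that member of $V'$, and onward along the layer of that exit. Delete one member of $V'$ so that $P$ avoids $V'$. Apart from its entry, its exit and $u$, no vertex of $P$ in $H$ has a neighbor in $K\cup V'$. We replace $T$ by $V$ and append $K,V'$.

\smallskip
\textit{Case 2: the answer is no.} As $L\geq M/4$, there are no $M/4$ disjoint paths from $U$ to $U'$ through $I\setminus X$. By Menger's theorem, after deleting fewer than $M/4$ vertices from $U\cup U'$, there is a set $X^*\subseteq I$ with $|X^*|\leq5M/4$ that meets every path from $U$ to $U'$ through $I$.

Let $I^-$ be the union of the components of $I\setminus X^*$ adjacent to $U$, and define $I^+$ likewise for $U'$. Then $U\cup I^-$ and $U'\cup I^+$ are anticomplete. As $U$ and $U'$ are larger than $X^*$, there are a layer $P^-$ with entry in $U$ and a layer $P^+$ with exit in $U'$ that avoid $X^*$. In $H$, only the entry of $P^+$ can have a neighbor in $I^-$, and only the exit of $P^-$ can have a neighbor in $I^+\cup U'$. Moreover, $P^+$ avoids $I^-$ and $P^-$ avoids $I^+\cup U'$.

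Any $L$-subsets of $U$ and $U'$ are joined by $M$ disjoint paths through $I$, and at least $3M/4$ of these paths meet $X^*$ exactly once. Color the pair of subsets by the set of vertices in which $3M/4$ such paths meet $X^*$. By Lemma~\ref{lem:ramsey}, after shrinking $U$ and $U'$ this is always the same set $X_0$. Thus $(X_0,U)$ is $(tN,L,tN)$-linked through $I^-$, and $(X_0,U')$ is $(tN,L,tN)$-linked through $I^+$.

Apply Lemma~\ref{lem:component} to these two pairs in turn, with $X_0$ as the first set. The size of $X_0$ needed for this does not depend on $L$ or $\theta$, so our choice of $M$ is legitimate. We obtain components $K^-$ of $I^-$ and $K^+$ of $I^+$, and sets $V\subseteq U$, $X_1\subseteq X_0$ and $V'\subseteq U'$ of sizes $\rho(L)$, $\rho(tN)$ and $\theta$. We replace $T$ by $V$ and append $K^-,X_1,K^+,V'$. The set $X_1$ is assigned the integer $tN$. The bypasses of $K^-$ and $K^+$ are $P^+$ and $P^-$, respectively.

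\smallskip
In both cases it remains to undo the contractions. Suppose that an exit in $V'$ was formed from $x\in D$ and its successor $y$. We represent it by $y$, and we add $x$ to the last set $K$ or $K^+$ if $x$ has a neighbor there. This preserves connectedness and linkedness, and every vertex of $V'$ still has a neighbor in that set. Each new bypass, followed along its layers to $A$ and $B$, has at most four vertices with a neighbor in the set it bypasses. Indeed, an exit accounts for at most two vertices, and vertices before $Y$ or after $Y_j$ have no neighbors strictly between these cuts.

\medskip
Now suppose that no stage is linked. We finish the frame in one of two ways.

If at least half of $T$ lies in $B$, then some cell has already been built. Let $K$ be the last connected set of the frame, let $P$ be its bypass, and let $T'=T\cap B$. We remove $T$ from the frame.

Otherwise we find a layer $P$, and at least $\theta/5$ layers starting from $T\setminus B$, such that strictly between $Y$ and $B$ the former is anticomplete to the latter. If $Y$ meets $B$, take for $P$ a layer ending in $Y$. If not, apply \eqref{st:barely} to the last stage: at most $M$ layers meet $X$, and each other inner part is anticomplete to one of the two given by \eqref{st:barely}. Shrink $T$ to the chosen layers. Let $K$ be the union of their parts strictly between $Y$ and $B$, and let $T'$ be the set of their right ends.

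In either case $P$ avoids $K$ and has at most four vertices with a neighbor in $K$. If some vertex of $P$ has a neighbor $z\in T'$, take the first such vertex, and let $P$ end by stepping from it to $z$. Delete $z$ from $T'$; in the second case, also delete the rest of its layer from $T\cup K$. Finally let $K_n=K\cup T'$. Then $P$ is a bypass of $K_n$.

Conditions \ref{F1}, \ref{F3} and \ref{F4} now hold. Condition \ref{F2} holds because the boundaries are pairwise disjoint cuts, and because $U\cup I^-$ is anticomplete to $U'\cup I^+$ in Case~2. For \ref{F5}, the boundaries divide $G$ into consecutive closed intervals, each giving rise to at most two cells. Since the boundaries are disjoint, $N[v]$ lies within two consecutive intervals. It therefore meets only their cells and possibly one further cell on each side. This completes the proof of Theorem~\ref{thm:frame}.
\end{proof}

\section{From frames to layered wheels}\label{sec:wheel}

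\begin{proof}[Proof of Theorem~\ref{thm:strip}]
Let $q,r$ be given by Lemma~\ref{lem:grid}, and let $w=\max\{t,18,3q+r+2\}$. We use induction on $k$. By Lemma~\ref{lem:dichotomy}, we may assume that the given strip $G$ is $t$-tight, so all its substrips are $w$-tight. If $k<w$, a taut substrip of order $k$ is a $w$-layered wheel by Lemma~\ref{lem:cuts}. So let $k\geq w$.

Let $N\geq k$ be an order that suffices for $k-1$. Choose $\rho(\ell)$ so that whenever the $(k-1)$-subsets of a set of size $\rho(\ell)-2$ are colored with $2^k$ colors, there is a monochromatic set of size $2\ell+1$. By Theorem~\ref{thm:frame}, after passing to a taut substrip we may assume that $G$ has an $(N,\rho)$-frame. We use the notation of Section~\ref{sec:frames}.

Let $R=A\cup B\cup Z_1\cup\cdots\cup Z_n$. Give \textit{position} $0$ to the vertices of $A$, position $2j-1$ to those of $K_j$, position $2j$ to those of $T_j$, and position $2n$ to those of $B\setminus K_n$. An \textit{ear} is a path with both ends in $R$ and interior outside $R$. It \textit{jumps} $j\in\poi_n$ if its left end has position at most $2j-2$ and its right end has position at least $2j$.

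For each $j$, let $E_j$ be a shortest path from a vertex of position at most $2j-2$ to a vertex of position at least $2j$ whose interior lies in the bypass of $K_j$. Then $E_j$ is an ear that jumps $j$. An interior vertex of $E_j$ has a neighbor in $R$ only if it is next to an end of $E_j$ or is one of the at most six vertices with a neighbor in $K_j$.

Choose a minimal family of these ears that together jump all of $\poi_n$. The indices jumped by an ear form an interval. By minimality, these intervals have distinct first elements and distinct last elements. Let $U$ be the set of vertices of the chosen ears that are not in $K_1\cup\cdots\cup K_n$. Declare a vertex of $U$ to be a hub if it lies in $R$ or has a neighbor in $R$. Each $T_j$ contains at most two vertices of $U$, and from now on we do not use these as members of $T_j$.

Say that a vertex of $U$ is \textit{attached} to $j\in\poi_n$ if it has a neighbor in $K_j$, to $0$ if it lies in $A$, and to $n+1$ if it lies in $B$. Such a vertex is a hub.

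\sta{\label{st:arches}There are pairwise anticomplete induced paths $P_1,\ldots,P_s$ in $U$, with the first vertex of $P_i$ attached to $a_i$ and the last to $b_i$, such that
\begin{itemize}
\item $0=a_1<\cdots<a_s\leq n-1$ and $2\leq b_1<\cdots<b_s=n+1$;
\item $a_i+2\leq b_i$ and $a_{i+1}<b_i\leq a_{i+2}$, whenever these are defined;
\item the only vertices of these paths in $A\cup B$ are the first of $P_1$ and the last of $P_s$.
\end{itemize}}

For a component $C$ of $U$, let $a(C)$ and $b(C)$ be the least and greatest indices to which a vertex of $C$ is attached. Every chosen ear meets $U$ in a non-empty connected set. If the ear jumps $j$, then by \ref{F3} this set is attached to an index below $j$ and to an index above $j$. So the open intervals $(a(C),b(C))$ cover $\poi_n$. Take a minimal subcover, ordered from left to right; this gives the inequalities. In each of its components take a shortest path from a vertex attached to $a(C)$ to a vertex attached to $b(C)$. This proves \eqref{st:arches}.
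\medskip

We call the paths $P_i$ \textit{arches}. The arch $P_i$ \textit{starts} at $a_i$, \textit{ends} at $b_i$, and \textit{passes over} the indices strictly between them. By \eqref{st:arches}, each $j\in\poi_n$ is of one of two types:
\begin{itemize}
\item two arches pass over $j$, and none starts or ends at $j$; or
\item one arch passes over $j$, at most one starts at $j$, and at most one ends at $j$.
\end{itemize}
For $0\leq j\leq n$, let $e_j$ be the number of arches with $a_i\leq j<b_i$. Then $e_j\in\{1,2\}$ and $e_0=e_n=1$.

We now describe what is placed in the $j$th cell. Let $S$ be an $\ell_{j-1}$-subset of $T_{j-1}$. Let $S'$ be an $\ell_j$-subset of $T_j$ if $j<n$, and let $S'=B\cap K_n$ if $j=n$. The $N$ paths given by \ref{F3} induce a tame strip. By induction, it has a substrip $W_j^0$ of order $k-1$ that is flat or a $w$-layered wheel. The left ends of $W_j^0$ lie in $S$, its right ends lie in $S'$, and its other vertices lie in $K_j$.

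If an arch ends at $j$, let $v$ be its last vertex. Let $Q$ be a shortest path in $K_j\cup\{v\}$ from $v$ to a vertex that has a neighbor in $W_j^0$ or lies in $B$. It exists by \ref{F3}, it avoids $W_j^0$, and only its last vertex can have a neighbor in $W_j^0$. If an arch starts at $j$, which requires $j<n$, define $Q'$ in the same way from its first vertex $v'$. Declare the last vertices of $Q$ and $Q'$ to be hubs. We obtain the block $W_j$ by the first of the following rules that applies.
\begin{enumerate}[{\rm (i)}]
\item If two arches pass over $j$, or if $Q$ ends in $B$, delete one layer of $W_j^0$.
\item If $Q$ and $Q'$ both exist and are not anticomplete, replace them by an induced path from $v$ to $v'$ in their union. Delete one layer of $W_j^0$.
\item Otherwise, if $Q$ exists, choose a neighbor $x\in W_j^0$ of its last vertex. If $Q'$ exists, choose $x'$ likewise. If both exist and lie on the same layer, keep only the part of that layer between them. In all other cases, delete the part of the layer of $x$ before $x$ and the part of the layer of $x'$ after $x'$, whichever are defined. Extend $Q$ to $x$ and $Q'$ to $x'$.
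\end{enumerate}

We call $W_j$ together with these connecting paths a \textit{piece}. Its vertices are covered by disjoint paths. These paths start at $k-e_{j-1}$ left ends of $W_j^0$, which we call \textit{incoming}, and at $v$ if it exists. They finish at $k-e_j$ \textit{outgoing} vertices, and at $v'$ if it exists. For $j<n$ the outgoing vertices are right ends of $W_j^0$, and for $j=n$ they lie in $B$.

If $e_{j-1}=2$, one left end of $W_j^0$ is not incoming. If $e_j=2$, one right end is not outgoing. We call these ends \textit{spare}, and declare them to be hubs if they belong to $W_j$.

A \textit{row of length $j$} is a choice of pieces in the first $j$ cells such that the outgoing set of each piece is the incoming set of the next, and the spare ends of consecutive pieces are distinct.

\sta{\label{st:row}There is a row of length $n$.}

We show by induction on $j\in\poi_{n-1}$ that every $\ell_j$-subset $S'$ of $T_j$ contains all right ends of $W_j^0$ for some row of length $j$. The same argument then supplies the last piece. For the first cell, use any $\ell_0$-subset of $T_0$.

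Suppose that the statement holds for $j-1\geq1$. We claim that there is an $\ell_{j-1}$-subset $S$ of $T_{j-1}$ such that every $(k-e_{j-1})$-subset of $S$ is the outgoing set of a row of length $j-1$ whose last spare right end, if any, lies outside $S$.

If $e_{j-1}=1$, color each $(k-1)$-subset of $T_{j-1}$ according to whether it is the outgoing set of a row of length $j-1$. By the inductive statement, a monochromatic set of size $\ell_{j-1}$ has the positive color, and so it serves as $S$.

If $e_{j-1}=2$, order $T_{j-1}$ linearly. Color each $(k-1)$-subset by the set of all $h$ such that, for some row, it is the set of right ends of $W_{j-1}^0$ and its $h$th element is spare. Take a monochromatic set of size $2\ell_{j-1}+1$. By the inductive statement its color contains some $h$. Let $S$ consist of its elements of even rank. Every $(k-2)$-subset of $S$ can be completed by an element of odd rank that comes $h$th. This proves the claim.

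Now, given $S'$, construct a piece in the $j$th cell from $S$ and $S'$. Its incoming set and its spare left end, if any, lie in $S$. By the claim, it extends a row of length $j-1$. This proves \eqref{st:row}.
\medskip

Let $W$ be the subgraph induced by the pieces of this row and the arches. The paths in the pieces and the arches join into disjoint paths covering $W$, each visiting the cells in increasing order. There are $k$ of them, since $k-1$ start at the incoming vertices of the first piece and one starts with $P_1$. By \ref{F1} and \eqref{st:arches} they are crossing paths of $G$. Thus $W$ is a $w$-tight substrip of order $k$, and \ref{W2} holds.

For \ref{W3}, consider an edge of $W$ with no hub as an end. If it has an end in $U$, then that end has no neighbor in $R$. So both ends lie on arches, and the edge is an edge of an arch. Otherwise, by \ref{F2}, both ends lie in one cell $Z_j$. Every vertex of $W\cap Z_j$ outside the $j$th piece is a hub, being in $U$ or a spare end of a neighboring piece. So the edge lies in the $j$th piece. By the choice of $Q$ and $Q'$, it is an edge of $W_j$ or of a layer.

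For \ref{W4}, put the following hubs of $W$ in $H_j$, for $j\in\poi_n$:
\begin{itemize}
\item the at most four hubs declared for the $j$th piece;
\item the at most six vertices of $E_j$ with a neighbor in $K_j$, if $E_j$ was chosen;
\item those among the first two vertices of the chosen ear, if any, with left end in $K_j\cup T_j$, and among the last two vertices of the chosen ear, if any, with right end in $T_{j-1}\cup K_j$.
\end{itemize}
Here the sets $T_j$ are as in the original frame. At most four hubs remain, coming from the ear that starts in $A$ and the ear that ends in $B\setminus K_n$. Assign each of them to a cell that its closed neighborhood meets, or arbitrarily if there is none. Then $|H_j|\leq18$. Every hub in $H_j$ whose closed neighborhood meets a cell has closed neighborhood meeting $Z_j$. So \ref{W4} follows from \ref{F5}.

Finally, each block is obtained by trimming $W_j^0$. Suppose that $W_j^0$ is flat for $w$ consecutive indices, and consider the first $3q$ of them, all of which are less than $n$. At least $k-2$ layers of $W$ enter the first of these blocks at incoming vertices, and in each block at most one of them leaves for an arch. So at least $k-2-3q\geq r$ layers traverse all $3q$ blocks from left end to right end. By \ref{F2} and flatness, the parts of $r$ such layers in these blocks are pairwise anticomplete induced paths. For every third index $j$, take $K_j$ together with the vertices of these paths in $Z_j$. By \ref{F2} and \ref{F3}, these $q$ sets are connected and pairwise anticomplete, and they satisfy the conditions of Lemma~\ref{lem:grid}, a contradiction. Hence \ref{W1} holds. This completes the proof of Theorem~\ref{thm:strip}.
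\end{proof}

\section{From strips to treewidth}\label{sec:tw}

It remains to find a strip for which the flat outcome is impossible. We use three earlier results. A \textit{strong $(f,l)$-block} consists of $f$ vertices and, for each pair of them, $l$ internally disjoint induced paths joining that pair, such that paths for different pairs meet only in common ends.

\begin{theorem}[Abrishami, Alecu, Chudnovsky, Hajebi, Spirkl \cite{tw7}]\label{thm:block}
For all $f,l,t\in\poi$, every graph of sufficiently large treewidth with no induced $t$-basic obstruction has a strong $(f,l)$-block.
\end{theorem}

\begin{lemma}[Chudnovsky, Hajebi, Spirkl {\cite[Lemma~3.6]{tw17}}]\label{lem:source}
For all $b,s,t\in\poi$ there are $f,g\in\poi$ with the following property. Let $G$ be a $K_{t+1}$-free graph with a strong $(f,g)$-block in which, for each pair, the interiors of its paths are pairwise anticomplete. Then $G$ has a $K_{b,b}$ induced minor or an induced subdivision of $K_s$ in which every edge is subdivided.
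\end{lemma}

\begin{theorem}[{\cite[Theorem~1.3]{tw16}} and {\cite[Lemma~3.6]{aboulker}}]\label{thm:minors}
For every $t\in\poi$ there exists $b\in\poi$ such that every graph with $K_{b,b}$ or $W_{b\times b}$ as an induced minor has an induced $t$-basic obstruction or an induced $(t,t)$-constellation.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:minors} and Ramsey's theorem, there exists $b\geq2$, depending only on $t$, such that every graph in which \ref{main_a} and \ref{main_b} fail is $b$-tame. Let $w$ be given by Theorem~\ref{thm:strip} for $b$. Let $f,g$ be given by Lemma~\ref{lem:source} for $b$, $t$ and $s=|V(W_{b\times b})|$. Let $N$ be an order that suffices in Theorem~\ref{thm:strip} for $\max\{k,g\}$, and let $l=N+(t+1)^g$.

Let $G$ have large treewidth, and suppose that all three outcomes fail. By Theorem~\ref{thm:block}, $G$ has a strong $(f,l)$-block. Fix a pair $x,y$ of its vertices; since $l\geq2$, they are non-adjacent. We claim that the union of the $l$ paths for this pair contains $g$ induced paths from $x$ to $y$ with pairwise anticomplete interiors.

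If $(t+1)^g$ of the interiors are single vertices, this follows from Ramsey's theorem. Otherwise $N$ of the interiors induce a $b$-tame strip, whose left ends are its neighbors of $x$ and whose right ends are its neighbors of $y$. As \ref{main_c} fails, Theorem~\ref{thm:strip} gives a flat substrip of order at least $g$. Its layers, extended to $x$ and $y$, prove the claim.

Doing this for every pair gives a strong $(f,g)$-block as in Lemma~\ref{lem:source}. So $G$ has $K_{b,b}$ or $W_{b\times b}$ as an induced minor, although $G$ is $b$-tame. This contradiction completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
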